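\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\DeclareMathOperator{\mcg}{Map}
\DeclareMathOperator{\pmcg}{PMap}
\DeclareMathOperator{\diffeo}{Diff}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\T}{\mathcal T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\bc}{\mathbf c}

\title[The sharp genus bound]{The sharp genus bound for homomorphisms between pure mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a nontrivial homomorphism between pure mapping class groups, from genus $g\geq4$ to genus $g'\leq(g-1)4^g$, is induced by a multi-embedding. This bound is optimal for every $g\geq 4$; the previous one was $6\cdot2^{g-4}$. The main step holds for all $g'$: an irreducible homomorphism that sends a non-separating Dehn twist to an element of infinite order is given by lifting to a branched cover.
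\end{abstract}

\maketitle

\section{Introduction}

For an orientable finite-type surface $S$, write $\mcg(S)$ for its mapping class group and $\pmcg(S)$ for the subgroup that fixes every puncture. One expects homomorphisms $\pmcg(S)\to\pmcg(S')$ to come from operations on surfaces. Aramayona and Souto \cite[Question 5]{AS2} made this precise by asking whether they always lift to the groups $\diffeo_c^+$ of orientation preserving diffeomorphisms with compact support in the interior. We answer their question in the following range.

\begin{theorem}\label{thm:lift}
Let $S$ and $S'$ be orientable finite-type surfaces of genus $g\geq4$ and $g'\leq(g-1)4^g$. Then every homomorphism $\pmcg(S)\to\pmcg(S')$ lifts to a homomorphism $\diffeo_c^+(S)\to\diffeo_c^+(S')$.
\end{theorem}

This is a consequence of a classification. Following De Pool \cite{DP}, call a finite family of embeddings $S\hookrightarrow S'$ with disjoint images a \emph{multi-embedding}. It \emph{induces} $\varphi$ if $\varphi(f)$ is obtained by copying a compactly supported representative of $f$ onto each image and extending by the identity.

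\begin{theorem}\label{thm:main}
Let $S$ and $S'$ be orientable finite-type surfaces of genus $g\geq4$ and $g'\leq(g-1)4^g$. Then every nontrivial homomorphism $\pmcg(S)\to\pmcg(S')$ is induced by a multi-embedding.
\end{theorem}

The first result of this kind is due to Aramayona--Souto \cite{AS1}, for $g\geq6$ and $g'\leq2g-1$. De Pool \cite{DP} proved both theorems for $g'\leq6\cdot2^{g-4}$, which to our knowledge was the best range available. For $g=4$ the bound goes from $6$ to $768$. As a closed surface embeds in no other connected surface, we also extend results of Chen--Lanier \cite{CL} and De Pool.

\begin{corollary}
If $S,S'$ are closed, $g\geq4$ and $g\neq g'\leq(g-1)4^g$, then there is no nontrivial homomorphism $\mcg(S)\to\mcg(S')$.
\end{corollary}

The bound in Theorem \ref{thm:main} is sharp. Whenever $S$ has a puncture or a boundary component, the conclusion fails for $g'=(g-1)4^g+1$, by a construction of Ivanov--McCarthy recalled in Appendix \ref{app}. That construction lifts mapping classes to a cover. Our main tool says that this is the only source of irreducible examples in which twists have infinite order, whatever the genus of $S'$. We write $S^\circ$ for $S$ with its boundary components replaced by punctures, and $\overline S$ for the closed surface obtained by filling all the punctures of $S^\circ$.

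\begin{theorem}\label{thm:cover}
Let $S$ have genus $g\geq4$, and let $S'$ have empty boundary and negative Euler characteristic. Suppose that $\varphi:\pmcg(S)\to\mcg(S')$ is irreducible and sends a non-separating Dehn twist to an element of infinite order. Then there is a branched cover $\pi:\overline{S'}\to\overline S$ such that every $\varphi(f)$ is represented by a lift of $f$. The branch values of $\pi$ and the images of the punctures of $S'$ are punctures of $S^\circ$.
\end{theorem}

To prove Theorem \ref{thm:cover} we realize $\varphi$ by a holomorphic map of Teichm\"uller spaces, using the work of Daskalopoulos--Mese \cite{DM}. From the degenerations of this map we find the homology of $\overline S$ inside that of $\overline{S'}$. This forces equality in the Schwarz lemma, and the equality produces the cover. The theorem is related to a question of Antonakoudis--Aramayona--Souto \cite[Question 1.3]{AAS} and to one of McMullen \cite[Question 4.5]{Farb}.

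We then deduce Theorem \ref{thm:main} from three estimates on finite groups, and from De Pool's description of homomorphisms that send twists to multitwists. This part depends on the classification of finite simple groups. We do not treat $g=3$, and we do not decide whether a larger bound holds when $S$ is closed.

\subsection*{Plan of the paper}
Section \ref{sec:prelim} lists the results we quote. Section \ref{sec:irred} contains the proof of Theorem \ref{thm:cover}, and Section \ref{sec:class} those of Theorems \ref{thm:main} and \ref{thm:lift}. Appendix \ref{app} shows sharpness.

\section{Preliminaries}\label{sec:prelim}

Our general reference is \cite{FM}. Surfaces are connected, orientable and of finite type. Curves are isotopy classes of essential simple closed curves, and $d_c$ is the Dehn twist about $c$. A \emph{multitwist} is a possibly empty product of powers of twists about disjoint curves or boundary components. A homomorphism is \emph{irreducible} if its image preserves no nonempty multicurve. We write $\Gamma_g$ for the mapping class group of the compact surface $S_g^1$ of genus $g$ with one boundary component.

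\subsection{Basic properties}
In this subsection $S$ has genus $g\geq3$. Then $\pmcg(S)$ is perfect and is generated by the non-separating twists, which are all conjugate.

\begin{lemma}\label{lem:central}
Let $\psi:\pmcg(S)\to G$ be onto and let $i(a,b)=1$. If $\psi(d_a)^k$ commutes with $\psi(d_b)$, then it is central in $G$.
\end{lemma}
\begin{proof}
Some Humphries generating set consists of $d_b$ and twists about curves disjoint from $a$.
\end{proof}

\begin{theorem}[Bridson \cite{Bri}]\label{thm:bridson}
Under a homomorphism $\pmcg(S)\to\mcg(S')$, the image of each Dehn twist has a positive power that is a multitwist.
\end{theorem}

\begin{theorem}[{De Pool \cite[Theorem 1.4, Proposition 6.1]{DP}}]\label{thm:depool}
If $\varphi:\pmcg(S)\to\pmcg(S')$ sends a non-separating twist to a nontrivial multitwist, then it is induced by a multi-embedding. In that case it lifts to a homomorphism $\diffeo_c^+(S)\to\diffeo_c^+(S')$.
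\end{theorem}

\subsection{Finite quotients}
Here $S$ is compact of genus $g\geq3$. Put $N_g=2^{g-1}(2^g-1)$.

\begin{theorem}[Berrick--Gebhardt--Paris \cite{BGP}]\label{thm:bgp}
A nontrivial transitive action of $\mcg(S)$ has degree at least $N_g$. If its degree is at most $2^{2g-1}$, then the degree is $N_g$, and a non-separating twist acts as an involution with $2^{2g-2}>N_g/2$ fixed points.
\end{theorem}

\begin{theorem}[Kielak--Pierro \cite{KP}]\label{thm:kp}
A nontrivial quotient of $\mcg(S)$ has order at least $|\Sp_{2g}(2)|>2^{2g^2+g-1}$. Every projective representation of $\mcg(S)$ of dimension less than $2g$, over any field, is trivial.
\end{theorem}

\subsection{Teichm\"uller space}
Let $\T(R)$ be the Teichm\"uller space of $R^\circ$. Its cotangent space at $X$ is the space $Q(X)$ of integrable holomorphic quadratic differentials, with the $L^1$ norm. The dual metric is the Teichm\"uller metric. By Royden \cite{Roy} it is the Kobayashi metric, so holomorphic maps do not expand it. By McMullen \cite{McM} it is comparable to an invariant complete K\"ahler metric of finite covolume, with bounded curvature and with injectivity radius bounded below on $\T(R)$. It dominates a multiple of the Weil--Petersson metric.

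The Weil--Petersson completion $\overline\T(R)$ is a CAT(0) space whose quotient is the Deligne--Mumford compactification. A geodesic with one endpoint in $\T(R)$ has its interior in $\T(R)$; see \cite{DW}. Each multicurve $\bc$ defines a stratum, the product of the Teichm\"uller spaces of the components of $R\setminus\bc$. In moduli space it is cut out locally by plumbing coordinates $t_c$, $c\in\bc$. The conormal line of $\{t_c=0\}$ is the tensor product of the cotangent lines of the two branches at the node. Each of these lines has nonnegative degree on any family of stable curves over a complete curve \cite{ACG}.

\begin{theorem}[{Daskalopoulos--Mese \cite[Corollary 1.3]{DM}}]\label{thm:dm}
Let $M$ be a complete K\"ahler manifold of finite volume with finitely generated fundamental group. Suppose that the image of $\rho:\pi_1(M)\to\mcg(R)$ contains two independent pseudo-Anosov elements, and that there is an equivariant map $\widetilde M\to\T(R)$ of finite Weil--Petersson energy. Then there is an equivariant pluriharmonic map $\widetilde M\to\T(R)$. If it has real rank at least $3$ at some point, it is holomorphic or antiholomorphic.
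\end{theorem}

\begin{theorem}[Imayoshi--Shiga \cite{IS}]\label{thm:is}
Let $M$ be a connected smooth quasi-projective variety and let $F:\widetilde M\to\T(R)$ be nonconstant, holomorphic and $\rho$-equivariant. Then $\rho$ has infinite image, and $F$ is the only $\rho$-equivariant holomorphic map.
\end{theorem}

The last theorem is usually stated for $\dim M=1$. The general case follows by restricting to curves.

\section{Irreducible homomorphisms}\label{sec:irred}

In this section we prove Theorem \ref{thm:cover}, and $\varphi$ is as in its statement. By Theorem \ref{thm:bridson}, each curve $c$ of $S^\circ$ determines rational weights $w_c(\gamma)$ such that
\[
\varphi(d_c^N)=\prod_\gamma d_\gamma^{Nw_c(\gamma)}
\]
for all sufficiently divisible $N$. Let $\varphi_*(c)$ be the multicurve on which $w_c\neq0$. It is nonempty if $c$ is non-separating. For a multicurve $\bc$, the union $\varphi_*(\bc)$ of the $\varphi_*(c)$ is again a multicurve. All of this is equivariant under $\varphi$.

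\subsection{A holomorphic map}

\begin{proposition}\label{prop:hol}
For one of the two orientations of $S'$, there is a nonconstant $\varphi$-equivariant holomorphic map $F:\T(S)\to\T(S')$.
\end{proposition}
\begin{proof}
The image of $\varphi$ is irreducible and contains a nontrivial multitwist. Hence it contains two independent pseudo-Anosov elements and has finite centralizer \cite{Iv}. In particular, boundary twists have images of finite order. Choose a normal subgroup of finite index in $\pmcg(S)$ whose images in $\pmcg(S^\circ)$ and in $\mcg(S')$ are torsion free. On this subgroup $\varphi$ factors through the first image $\Lambda$. Give $M=\T(S)/\Lambda$ McMullen's metric.

We construct an equivariant Lipschitz map. The stabilizer in $\Lambda$ of a pants decomposition $P$ has a finite index subgroup that maps to multitwists about $\varphi_*(P)$. So it has a bounded orbit in $\overline\T(S')$, and fixes a point $y_P$. Choose the $y_P$ equivariantly. Choose also a Bers pants decomposition $P(X)$ for each $X\in\T(S)$, measurably and equivariantly. For $X,Y$ at bounded distance the pairs $(P(X),P(Y))$ lie in finitely many orbits, so $y_{P(X)}$ and $y_{P(Y)}$ are at bounded distance.

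Let $\nu_X$ be the probability measure on $\T(S)$ with density proportional to $\max(0,1-\operatorname{dist}(X,\cdot))$. By bounded geometry, $X\mapsto\nu_X$ is Lipschitz in total variation. Let $u_0(X)$ be the barycenter of the image of $\nu_X$ under $Y\mapsto y_{P(Y)}$. Barycenters are $1$-Lipschitz for the $L^1$ Wasserstein distance \cite{St}, so $u_0:\T(S)\to\overline\T(S')$ is Lipschitz.

To move $u_0$ into $\T(S')$, take any smooth equivariant map $v:\T(S)\to\T(S')$. A partition of unity gives a function $\epsilon:M\to(0,1)$ with $\epsilon|dv|+|d\epsilon|\operatorname{dist}(u_0,v)\leq1$. The geodesic interpolation $(1-\epsilon)u_0+\epsilon v$ takes values in $\T(S')$ and is Lipschitz, so it has finite energy. Theorem \ref{thm:dm} now gives a $\Lambda$-equivariant pluriharmonic map $F$.

Take disjoint curves $a_1,a_2,a_3$ with connected complement. Suppose that $\prod\varphi(d_{a_i})^{k_i}=1$ with, say, $k_1\neq0$. Some curve meets $a_1$ once and misses $a_2,a_3$, so $\varphi(d_{a_1})^{k_1}$ is central in the image by Lemma \ref{lem:central}. This is impossible, as it has infinite order. Thus $\varphi$ is injective on a subgroup $\Z^3<\Lambda$. The induced map $\T(S)/\Z^3\to\T(S')/\Z^3$ is a homotopy equivalence, so it is nonzero on third de Rham cohomology. Therefore $F$ has rank at least $3$ somewhere, and it is holomorphic for one orientation of $S'$.

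Finally, $\varphi(f)\circ F\circ f^{-1}=F$ for all $f\in\pmcg(S)$, by Theorem \ref{thm:is}.
\end{proof}

\subsection{Degenerations}
The Kobayashi metric dominates a multiple of the Weil--Petersson metric, whose distance extends to the Deligne--Mumford compactification and induces its topology. So the finite manifold covers of moduli space are hyperbolically embedded in their compactifications. By the extension theorem of Kobayashi, Kwack and Kiernan \cite[\S6.3]{Kob}, holomorphic maps from a product of discs and punctured discs to such a cover extend over the polydisc, with values in the compactification.

Hence, near a point of the stratum of $\bc$, the map $F$ extends holomorphically in the coordinates $t_c^{1/N}$. If $\gamma$ is a node of the image of that point, then $t_\gamma\circ F$ vanishes only where some $t_c$ does, so it is a unit times a monomial. Comparing monodromies gives
\begin{equation}\label{eq:plumb}
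t_\gamma\circ F=(\text{unit})\cdot\prod_{c\in\bc}t_c^{\,w_c(\gamma)}.
\end{equation}
It follows that \emph{all weights are nonnegative}, and that $F$ sends the stratum of $\bc$ holomorphically to the stratum of $\varphi_*(\bc)$.

Let $A$ be a component of $S\setminus\bc$ and $R$ a component of $S'\setminus\varphi_*(\bc)$. We say that $A$ \emph{moves} $R$ if the stabilizer of $R$ in $\pmcg(A)$ has infinite image in $\mcg(R)$. By Theorem \ref{thm:is}, this holds exactly when the map from the stratum to $\T(R)$ depends on the factor $\T(A)$. By uniqueness in the same theorem, the map then depends on no other factor. So \emph{each $R$ is moved by at most one $A$}.

In what follows, a \emph{torus} is a subsurface of $S$ of genus one with no punctures and two boundary components, both non-separating in $S$. If $W$ is a torus and $\gamma\in\varphi_*(\partial W)$, we say that $W$ moves a side of $\gamma$ if it moves the component of $S'\setminus\varphi_*(\partial W)$ on that side.

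\begin{lemma}\label{lem:sides}
Let $c$ be a non-separating curve and let $\gamma\in\varphi_*(c)$.
\begin{enumerate}
\item If $x$ is disjoint from $c$ and $S\setminus(c\cup x)$ is connected, then $\gamma\notin\varphi_*(x)$.
\item Every torus with $c$ in its boundary moves a side of $\gamma$.
\item Two tori with disjoint interiors do not move the same side of $\gamma$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $W$ be a torus with boundary $y_1\cup y_2$ whose interior misses $c$, and put $\bc=c\cup y_1\cup y_2$. A general pencil of plane cubics has twelve singular members, each irreducible with one node, and its base points give sections of self-intersection $-1$. Use the pencil and two of these sections for $W$, and constant curves for the rest of $S\setminus\bc$. This gives a family of stable curves over $\mathbb P^1$. After a finite base change, $F$ turns it into a family of stable curves in which each curve of $\varphi_*(\bc)$ is a persistent node.

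Let $e(\gamma)\geq0$ be the sum of the degrees of the two cotangent lines at the node $\gamma$, divided by the degree of the base change. By \eqref{eq:plumb}, the conormal line at $\gamma$ maps to the product of the conormal lines at the curves $y\in\bc$, raised to the powers $w_y(\gamma)$. This map vanishes only at the singular cubics, to order $w_x(\gamma)$ if $x\subset W$ is the vanishing cycle. Therefore
\begin{equation}\label{eq:degree}
e(\gamma)=w_{y_1}(\gamma)+w_{y_2}(\gamma)-12\,\overline w(\gamma),
\end{equation}
where $\overline w$ is a convex combination of functions $w_x$, with $x$ non-separating in $W$.

The pairs $(c,x)$ as in (1) form one orbit, so $m=\sum_{\gamma\in\varphi_*(c)}w_x(\gamma)$ does not depend on $x$. Choose $W$ with $y_1$ and $y_2$ non-separating in $S\setminus c$. Summing \eqref{eq:degree} over $\varphi_*(c)$ gives $0\leq2m-12m$. As weights are nonnegative, (1) follows.

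If instead $y_1=c$, then $\overline w(\gamma)=0$ by (1), so $e(\gamma)>0$. Hence one of the components adjacent to $\gamma$ varies in the family. This proves (2).

Suppose that $W_1$ moves the component $R$ on one side of $\gamma$. The complement of $W_1$ does not move $R$, so $R$ is also a component of $S'\setminus\varphi_*(\partial W_1\cup\partial W_2)$ for any torus $W_2$ in that complement. If $W_2$ moved the same side, then by symmetry $R$ would be moved by both tori. This proves (3).
\end{proof}

\subsection{Orienting the curves}
Orient a non-separating curve $c$ and let $\gamma\in\varphi_*(c)$. A torus with $c$ in its boundary lies to the left or to the right of $c$. Each left torus has interior disjoint from some right torus, and conversely. By Lemma \ref{lem:sides}, each moves exactly one side of $\gamma$, and two left tori that miss a common right torus move the same side.

A left torus is a regular neighborhood in $S\setminus c$ of the left copy of $c$ together with a \emph{tethered chain}: two curves meeting once, joined to that copy by an arc. The surface $S\setminus c$ has genus at least $3$, so its graph of disjoint tethered chains is connected, by Hatcher--Vogtmann \cite{HV}. For the same reason, two disjoint tethered chains miss a common right torus. Thus all left tori move one side of $\gamma$, and all right tori move the other. Orient $\gamma$ so that the first side is on its left. In this way $\varphi_*(c)$ becomes a $1$-cycle, which depends equivariantly on the oriented curve $c$.

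\begin{lemma}\label{lem:bp}
Let $a,a'$ be disjoint oriented non-separating curves that cut $S$ into two subsurfaces $A_1,A_2$ of positive genus, with $A_1$ to the left of $a$ and to the right of $a'$. Let $U$ be the union of the components of $S'\setminus\varphi_*(a\cup a')$ moved by $A_1$. Then $\partial U=\varphi_*(a)-\varphi_*(a')$.
\end{lemma}
\begin{proof}
One of $A_1,A_2$ has genus at least $2$. So there are three tori with disjoint interiors, each having $a$ or $a'$ in its boundary. As a curve has only two sides, Lemma \ref{lem:sides} shows that $\varphi_*(a)$ and $\varphi_*(a')$ have no curve in common.

Now $A_1$ contains a left torus of $a$, and $A_2$ contains a right one. So the component to the left of a curve of $\varphi_*(a)$ is moved by $A_1$, and the component to its right is moved by $A_2$. For $a'$ the roles are reversed.
\end{proof}

The next proof uses handle pushing, which also plays a central role in \cite{CS}.

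\begin{proposition}\label{prop:transfer}
There is a linear injection $\Theta:H^1(\overline S;\mathbb R)\to H^1(\overline{S'};\mathbb R)$ that is equivariant for a finite index subgroup of $\pmcg(S)$.
\end{proposition}
\begin{proof}
For an oriented non-separating curve $c$, let $\tau(c)\in H_1(\overline{S'};\mathbb Q)$ be the class of $\varphi_*(c)$. Let $V$ be the span of these classes.

\textbf{Step 1.} \emph{The class $\tau(c)$ depends only on the class of $c$ in $H_1(\overline S)$.}
Lemma \ref{lem:bp} gives $\tau(a)=\tau(a')$ for the pairs considered there. The same holds if $a,a'$ cobound a once-punctured annulus, since both then form such a pair with a third curve. So $\tau(c)$ depends only on the isotopy class of $c$ in $\overline S$. By Putman \cite{Put}, two homologous non-separating curves in $\overline S$ are joined by a sequence of homologous curves in which consecutive terms are disjoint. This completes the step. In particular, $\pmcg(S)$ acts on $V$ through $\Sp_{2g}(\Z)$.

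\textbf{Step 2.} \emph{Some twist acts on $V$ with infinite order.}
Take disjoint one-holed tori $Y_1,Y_2\subset S$, non-separating curves $z_j\subset Y_j$, and curves $\zeta_j\in\varphi_*(z_j)$. Let $W$ be a torus that contains $Y_1$ and misses $Y_2$, with homologous boundary curves $a_0,a_1$. Push $Y_1$ around a simple loop that misses $Y_2$ and crosses each of $a_0,a_1$ once. For the appropriate direction, this gives a mapping class $u=d_\ell d_{\ell'}^{-1}$ with $u(a_0)=a_1$. Put $a_i=u^i(a_0)$.

Apply Lemma \ref{lem:bp} to the pair $a_i,a_{i+1}$, with $A_1=u^i(W)$, and use geodesic representatives on $S'$. By Lemma \ref{lem:sides}(1), each $\zeta_j$ lies inside a complementary component, on which $d_{z_j}^N$ has infinite order. Hence $U$ contains $\zeta_1$ and misses $\zeta_2$. So if $\delta$ is a fixed path from $\zeta_1$ to $\zeta_2$, the algebraic intersection numbers $\delta\cdot\varphi_*(a_i)$ form a nonconstant arithmetic progression.

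Thus the multitwist $\varphi(u^N)$ changes the class of $\varphi_*(a_0)$ in $H_1(S'\setminus(\zeta_1\cup\zeta_2))$. So $\tau(a_0)$ has nonzero algebraic intersection with one of its curves, say with a curve of $\varphi_*(\ell)$. Since weights are nonnegative, $\sum_\gamma w_\ell(\gamma)(\tau(a_0)\cdot\gamma)^2>0$. Hence no power of $d_\ell$ fixes $\tau(a_0)$.

\textbf{Step 3.} \emph{The space $V$ contains the standard representation.}
By superrigidity \cite[\S16]{BMS}, the action on $V$ of some finite index subgroup of $\Sp_{2g}(\Z)$ extends to an algebraic representation of $\Sp_{2g}$. By Zariski density, $\tau(c)$ is fixed by the stabilizer of the vector $[c]$. The irreducible representations with a nonzero vector fixed by such a stabilizer are the symmetric powers of the standard one, so $V$ is a sum of these. A transvection has a Jordan block of size $k+1$ on the $k$th power, while a multitwist $m$ satisfies $(m-1)^2=0$ on homology. So only $k\leq1$ occurs, and $k=1$ does occur by Step 2. Poincar\'e duality gives $\Theta$.
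\end{proof}

\subsection{The cover}
For $X\in\T(S)$ write $X'=F(X)$, and let $F^*:Q(X')\to Q(X)$ be the coderivative of $F$. We first check that $\Theta$ sends holomorphic $1$-forms on $\overline X$ to holomorphic $1$-forms on $\overline{X'}$.

By the theorem of the fixed part \cite{Sch}, the Hodge components of $\Theta$ are again equivariant. Those of type $(1,-1)$ and $(-1,1)$ vanish on $H^{1,0}$ and on $H^{0,1}$, respectively. Since $H^1(\overline S;\C)$ is irreducible, both are zero, as required. Irreducibility also shows that $\Theta$ multiplies the intersection form by a constant, which is positive by the Riemann bilinear relations. We rescale $\Theta$ so that this constant is $1$.

The proof below combines two known ideas. Squares of $1$-forms are extremal for the period map, as in Kra \cite{Kra}. A Riemann surface can be recovered from push-forward measures, as in Markovic \cite{Mar}; see also \cite{BS}.

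\begin{proposition}\label{prop:map}
If $\overline X$ is not hyperelliptic, there is a nonconstant holomorphic map $\pi:\overline{X'}\to\overline X$ that sends its critical points and the punctures of $X'$ to punctures of $X$.
\end{proposition}
\begin{proof}
Let $\omega\neq0$ be a holomorphic $1$-form on $\overline X$. By Rauch's variational formula, the cup product of $\omega$ with its derivative along a Beltrami differential $\mu$ is a universal multiple of $\int\mu\,\omega^2$. As $\Theta$ is flat, real and preserves cup products, we get
\[
F^*\big((\Theta\omega)^2\big)=\omega^2,\qquad\|(\Theta\omega)^2\|_1=\|\omega^2\|_1 .
\]
Since $F$ does not expand the Teichm\"uller metric, $dF(\overline\omega/\omega)$ is represented by some $\nu$ with $\|\nu\|_\infty\leq1$. The two identities give $\int\nu(\Theta\omega)^2=\|(\Theta\omega)^2\|_1$, which forces $\nu=\overline{\Theta\omega}/\Theta\omega$. Therefore
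\begin{equation}\label{eq:extremal}
\int_{X'}\frac{\overline{\Theta\omega}}{\Theta\omega}\,q=\int_X\frac{\overline\omega}{\omega}\,F^*q\qquad\text{for all }q\in Q(X').
\end{equation}

Fix a basis $\omega_0,\dots,\omega_{g-1}$ of $1$-forms. Let $\kappa=(\omega_j/\omega_0)_{j\geq1}$ and $\kappa'=(\Theta\omega_j/\Theta\omega_0)_{j\geq1}$, which are meromorphic maps to $\C^{g-1}$. We claim that the following finite measures agree:
\begin{equation}\label{eq:measures}
\kappa'_*\Big(\frac{\overline{\Theta\omega_0}}{\Theta\omega_0}\,q\Big)=\kappa_*\Big(\frac{\overline{\omega_0}}{\omega_0}\,F^*q\Big).
\end{equation}
Let $\lambda\neq0$ be a linear form on $\C^{g-1}$, and apply \eqref{eq:extremal} to $\omega=(\lambda\circ\kappa-z)\omega_0$ for all $z\in\C$. We see that the images of the two measures under $\lambda$ have the same convolution with $\overline z/z$. Now $\partial_{\bar z}^2(\overline z/z)=\partial_{\bar z}(1/z)$ is a nonzero multiple of the Dirac mass, so these images are equal. As $\lambda$ is arbitrary, the two measures have the same Fourier transform. This proves \eqref{eq:measures}.

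For $q=(\Theta\omega_0)^2$ we obtain $\kappa'_*|\Theta\omega_0|^2=\kappa_*|\omega_0|^2$. Comparing supports, $\kappa$ and $\kappa'$ have the same image in $\mathbb P^{g-1}$. As $\kappa$ is the canonical embedding, we may define $\pi=\kappa^{-1}\circ\kappa'$. Write $\Theta\omega_0=h\,\pi^*\omega_0$. The same equality of measures says that $|h|^2$ sums to $1$ over a generic fiber. So the meromorphic function $h$ is bounded, hence constant. Now \eqref{eq:measures} says that $F^*q=(\overline h/h)\,\pi_*q$, where $\pi_*$ is the trace on quadratic differentials. In particular, $\pi_*q$ has poles only at punctures of $X$.

Let $x'$ be a critical point or a puncture of $X'$, with local degree $e$, and let $x=\pi(x')$. The divisor $2K_{\overline{X'}}-\pi^*x+2x'$ has degree at least $2g'$, so it has no base points. Thus some $q\in Q(X')$ has order exactly $e-2$ at $x'$, and order at least the local degree at the other preimages of $x$. Under $z=u^e$ the trace of $u^{e-2}du^2$ is $dz^2/(ez)$. So $\pi_*q$ has a pole at $x$, and $x$ is a puncture.
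\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cover}]
Consider the orientation preserving branched covers $\pi:\overline{S'}\to\overline S$ that send critical points and punctures to punctures. Pulling back complex structures gives holomorphic maps $F_\pi:\T(S)\to\T(S')$, and there are only countably many of these. By Proposition \ref{prop:map}, the analytic sets $\{F=F_\pi\}$ cover a nonempty open set. By Baire's theorem, $F=F_\pi$ for some $\pi$.

Choose representatives of $f$ and $\varphi(f)$, and put $\pi'=f\circ\pi\circ\varphi(f)^{-1}$. By equivariance, $F_{\pi'}=F_\pi$. After an isotopy of $\varphi(f)$, both $\pi$ and $\pi'$ are therefore holomorphic maps $\overline{X'}\to\overline X$ for one pair of complex structures. Their traces agree on $Q(X')$, since both equal $F^*$.

Suppose that $\pi\neq\pi'$, and take a generic $x'$ with $x=\pi(x')\neq\pi'(x')$. Both maps have degree at most $(g'-1)/3$. By Riemann--Roch, some $q\in Q(X')$ vanishes at all points of $\pi^{-1}(x)\cup\pi'^{-1}(x)$ except $x'$. Its two traces differ at $x$, a contradiction. Hence $\pi\circ\varphi(f)=f\circ\pi$.
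\end{proof}

\section{Classification of homomorphisms}\label{sec:class}

Throughout this section $g\geq4$. To prove Theorem \ref{thm:main} we exclude three phenomena in its range: twists of finite order, covers of degree greater than one, and permuted subsurfaces.

\subsection{No torsion}
We refine the argument of \cite[Section 5.1]{DP}, from which the case $n=2$ below is adapted.

\begin{proposition}\label{prop:torsion}
Let $R$ have empty boundary, negative Euler characteristic and genus $h\leq(g-1)4^g$. If $\psi:\Gamma_g\to\mcg(R)$ sends a non-separating twist to an element of finite order, then $\psi$ is trivial.
\end{proposition}
\begin{proof}
For non-separating $c$ put $v_c=\psi(d_c)$. Let $n$ be the order of $v_c$ modulo the center of the image. The elements $v_c^n$ are central and conjugate, so they are all equal. If $n=1$, the image is abelian and hence trivial. We rule out $n\geq2$, using that finite subgroups of $\mcg(R)$ act faithfully and conformally on $\overline R$ by Nielsen realization.

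Let $n=2$. Modulo the finite group $\langle v_c^2\rangle$, the twists about a chain of $2g+1$ curves generate a non-abelian quotient of $\Sym_{2g+2}$, which must be the whole symmetric group. So $h\geq2$, and the Hurwitz bound gives $(2g+2)!\leq84(h-1)$. This is false.

Let $n\geq3$. Take $g$ disjoint one-holed tori, containing curves $a_i,b_i$ that meet once, and put $G_i=\langle v_{a_i},v_{b_i}\rangle$. These groups commute, so $G_1\cdots G_g$ surjects onto $\prod G_i/Z(G_i)$. Each factor is a quotient of the $(2,3,n)$ triangle group, and $v_{a_i}$ has order $n$ in it by Lemma \ref{lem:central}.

If $n\leq5$, the quotient of the braid group $B_3$ by the $n$th power of a generator is finite. So $G_i$ is finite, and $G_i/Z(G_i)$ is $A_4$, $\Sym_4$ or $A_5$. Thus some finite subgroup $H$ of the image surjects onto $A_4^g$. If $n\geq6$, the finite group $H=\langle v_{a_1},\dots,v_{a_g}\rangle$ surjects onto $(\Z/n)^g$. In every case $H$ surjects onto $(\Z/p)^g$ for a prime $p$, where either $p$ is odd and $|H|\geq6^g$, or $p=2$ and $|H|\geq8^g$.

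Suppose that $\overline R/H$ has genus $k$ and has $s$ cone points of order divisible by $p$. Then $2k+\max(s-1,0)\geq g$. By Riemann--Hurwitz,
\[
2h-2\geq6^g\cdot\frac{2g-4}{3}\qquad\text{or}\qquad2h-2\geq8^g\cdot\frac{g-3}{2},
\]
respectively. Both numbers exceed $2(g-1)4^g$ for $g\geq4$, a contradiction.
\end{proof}

\subsection{Counting sheets}
The group $\widehat\Gamma=\pi_1(S_g^1)\rtimes\Gamma_g$ is the mapping class group of $S_g^1$ with a marked point, and $\pi_1(S_g^1)$ is its point-pushing subgroup.

\begin{proposition}\label{prop:sheets}
Suppose that $\widehat\Gamma$ acts on a set $\Omega$ with $|\Omega|<4^g$, and that $\pi_1(S_g^1)$ acts transitively. Then $|\Omega|=1$.
\end{proposition}
\begin{proof}
Let $x$ be a non-separating simple loop at the marked point. It suffices to show that $x^2$ acts trivially. Indeed, all such loops are conjugate in $\widehat\Gamma$, and for two standard generators $x,x'$ one of $xx'^{\pm1}$ is again such a loop. So the image of $\pi_1(S_g^1)$ will be an equivariant quotient of the irreducible module $H_1(S_g^1;\Z/2)$. A transitive abelian group is regular, so $|\Omega|$ will be $1$ or $4^g$.

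Let $Y$ be a one-holed torus containing $x$. Let $E$ be the mapping class group of $Y$ with the marked point, and let $\Pi=\pi_1(Y)\lhd E$. We have $x=s's^{-1}$, where $s,s'$ are the commuting twists about the boundary curves of an annulus around $x$. We may write $\Pi=\langle x,y\rangle$ with $ysy^{-1}=s'$. The group $E$ is generated by conjugates of $s$, and it induces all automorphisms of $\Pi$ of determinant one. In particular $x$, $y$ and $xy$ are conjugate in $E$.

\begin{claim}\label{claim:seven}
In any action of $E$ on at most $7$ points, $x^2$ acts trivially.
\end{claim}
\begin{proof}[Proof of Claim \ref{claim:seven}]
The permutation $x$ is even. If $x^2\neq1$, it has order $3$ or cycle type $(4,2)$, $(3,2,2)$, $(5)$ or $(7)$.

If $x$ has order $3$, the image of $\Pi$ is a nontrivial quotient of the solvable $(3,3,3)$ triangle group. Its abelianization is a nonzero equivariant quotient of $(\Z/3)^2$, so it is $(\Z/3)^2$, and $s$ acts on it with order $3$. Then $27$ divides $7!$, which is false.

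For type $(4,2)$ the centralizer of $x$ is $\Z/4\times\Z/2$. So $s^2$ and $s'^2=x^2s^2$ lie in $\{1,x^2\}$, and exactly one is trivial. But they are conjugate.

For the other types let $p=3,5,7$, respectively. The centralizer of $x$ has a unique Sylow $p$-subgroup $C_x$. It lies in $\langle x\rangle$ and is generated by a $p$-cycle. The $p$-parts of $s$ and $s'$ are distinct elements of $C_x$, conjugate under $y$. So $y$ normalizes $C_x$ without centralizing it. By symmetry, $C_x$, $C_y$ and $C_{xy}$ are distinct normal subgroups of the image of $\Pi$. They commute, so their supports are disjoint. This gives $3p\leq7$, which is false.
\end{proof}

Assume now that $x^2$ acts nontrivially on $\Omega$. Let $L$ be the mapping class group of the complement of $Y$, which has genus $g-1$. It commutes with $E$. The mapping class group of the complement of the annulus preserves the support of $x^2$, is normally generated by $L$, and contains $s's^{-1}=x$. So $L$ does not fix this support pointwise. Hence there is an orbit $O$ of $E\times L$ on which both $x^2$ and $L$ act nontrivially.

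The $E$-orbits in $O$ are all isomorphic; let $\Delta$ be one. If $\Delta=O$, then the image of $L$ acts freely on $O$, so it has order less than $4^g$. This contradicts Theorem \ref{thm:kp}. Thus $|O/E|\geq N_{g-1}$ by Theorem \ref{thm:bgp}, and $|\Delta|<4^g/N_{g-1}<10$. By the claim, $|\Delta|$ is $8$ or $9$. It follows that
\[
|O/E|<2^{2g-3}\qquad\text{and}\qquad|\Omega\setminus O|<2^{g+1}\leq2^{2g-3}.
\]
Let $t\in L$ be a non-separating twist. By Theorem \ref{thm:bgp}, $t^2$ acts trivially on $\Omega\setminus O$ and on $O/E$. So it acts on each $E$-orbit in $O$ through the centralizer $Z$ of $E$ in $\Sym(\Delta)$. Since $t$ is conjugate to $s$ and to $s'$, we have $t^2\neq1$ on $\Omega$. Thus $Z\neq1$. Also $Z$ acts freely, so $|Z|$ divides $|\Delta|$.

If $|Z|\geq4$, the centralizer of $Z$ in $\Sym(\Delta)$ has prime power order. It contains the image of $E$, which is generated by one conjugacy class and is therefore cyclic. Then $x$ acts trivially on $\Delta$, a contradiction. If $|Z|=3$, then $\Pi$ acts trivially on the three points of $\Delta/Z$, by the claim and because $x$ is even. Its kernels on the three $Z$-orbits form an $E$-invariant set of normal subgroups of index $3$. This is impossible, since $E$ permutes the four such subgroups transitively.

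Hence $|Z|=2$, $|\Delta|=8$, and $t^4$ acts trivially. Then $s$ has order $4$ on $\Delta$, so $s^2$ moves at least half of $O$. On the other hand, $t$ preserves more than half of the $E$-orbits in $O$ by Theorem \ref{thm:bgp}, and $t^2$ is trivial on those. So $t^2$ moves fewer points of $\Omega$ than its conjugate $s^2$, which is absurd.
\end{proof}

\subsection{Counting components}
Put $K=4g-2$ and $B=2(g-1)4^g$, and note that $B/N_g<K-1$. Call a finite group \emph{small} if each of its composition factors is a subquotient of $\Sym_K$. This class is closed under subgroups, quotients and extensions. For a non-abelian simple group $T$, let $P(T)$ be the least index of a proper subgroup. If $T$ is small, then $P(T)\leq K$. To see this, take a minimal subgroup of $\Sym_K$ that maps onto $T$, and consider the stabilizer of a point it moves.

\begin{lemma}\label{lem:simple}
A nontrivial finite quotient of $\Gamma_g$ has no small subgroup of index less than $B$.
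\end{lemma}
\begin{proof}
Otherwise some non-abelian simple quotient $T$ has such a subgroup $H$. As $P(T)\geq N_g>K$, the group $T$ is not small, so $H$ lies in a maximal subgroup $M$. Since $[M:H]<B/N_g<K$, the group $M$ is small. Put $m=[T:M]$. Then
\[
120\leq N_g\leq P(T)\leq m<B.
\]
By Theorem \ref{thm:kp}, $|T|\geq|\Sp_{2g}(2)|$. This exceeds $B^4$ for $g\geq5$, and $B^5$ for $g\geq6$. We go through the simple groups, using the orders and minimal degrees in \cite{Atlas} and \cite[Table 4]{GMPS}.

\emph{Alternating groups.} If $T=A_r$, then $r\geq N_g$ and $m<\binom r2$. So $M=A_{r-1}$, which is not small.

\emph{Sporadic and exceptional groups.} Those with $P(T)\geq120$ satisfy $|T|<P(T)^5$, which excludes $g\geq6$. Those with $P(T)<8192$ have order less than $10^{14}$, which excludes $g=5$. For $g=4$ only $T=Co_3$ remains. Then $M=McL.2$, which is not small.

\emph{Classical groups.} By Theorem \ref{thm:kp}, the natural module has dimension $r\geq2g$. Suppose first that $g\geq5$. By Burness \cite{Bur}, the action on $T/M$ has a base of size at most $4$, unless $M$ stabilizes a subspace or is an orthogonal subgroup $O_r^\pm(q)$ of $\Sp_r(q)$. Such a base would give $|T|\leq m^4$, and $O_r^\pm(q)$ is not small. So $M$ stabilizes a subspace; see \cite{KL} for the structure of these groups.

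If $T$ is linear, or the subspace is totally singular of dimension at least $g$, then $M$ has a linear composition factor of dimension at least $g$. This factor has $P\geq2^g-1>K$. If the subspace is a line or a nondegenerate plane, then $M$ has a classical composition factor of dimension at least $r-2$, with $P\geq2^{r-4}>K$. There remain the totally singular subspaces of dimension $2\leq k<g$ and the nondegenerate ones of dimension $3\leq k\leq r/2$. For these,
\[
m\geq2^{k(r-k)-k(k+1)/2}\qquad\text{and}\qquad m\geq2^{k(r-k)-3},
\]
respectively. In both cases $m\geq2^{4g-7}\geq B$, a contradiction.

For $g=4$ we use the list of primitive groups of degree less than $2500$ \cite{RD}. The candidates for $T$ are $L_8(2)$, $L_9(2)$, $L_{10}(2)$, $\Sp_8(2)$, $\Sp_{10}(2)$, $\Omega_{10}^\pm(2)$ and $P\Omega_8^\pm(3)$. Up to automorphisms, their maximal subgroups of index less than $1536$ are stabilizers of lines and the subgroups $O_r^\pm(2)<\Sp_r(2)$. Each has a composition factor with $P\geq28>K$.
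\end{proof}

\begin{proposition}\label{prop:graph}
If $\Gamma_g$ acts on a connected graph with fewer than $B$ vertices and all valences at most $K$, then it fixes every vertex.
\end{proposition}
\begin{proof}
Let $G$ be the induced group of permutations of the vertices. Filter a vertex stabilizer by the pointwise stabilizers of the balls around that vertex. The successive quotients embed in products of copies of $\Sym_K$, so the stabilizer is small. By Lemma \ref{lem:simple}, $G$ is trivial.
\end{proof}

\subsection{Dehn twists to multitwists}
The last lemma allows us to close up the target.

\begin{lemma}\label{lem:fill}
Let $S'$ have genus at least $2$, and let $f\in\pmcg(S')$ have a positive power that is a multitwist. If the image $\overline f\in\mcg(\overline{S'})$ is a multitwist, then so is $f$.
\end{lemma}
\begin{proof}
Boundary twists do not affect the statement, so we may assume that $\partial S'=\emptyset$. Then $f$ fixes a point of $\overline\T(S')$ and induces an automorphism of the corresponding stable pointed curve. This automorphism is trivial exactly when $f$ is a multitwist. Forgetting the marked points and stabilizing gives the automorphism induced by $\overline f$, which is trivial. The forgetful maps between moduli stacks of stable curves are representable, so they are injective on automorphism groups \cite{ACG}.
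\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:lift}]
The case $g'\leq6$ is covered by \cite[Theorems 1.1 and 1.2]{DP}, so assume $g'>6$. The trivial homomorphism lifts. By Theorem \ref{thm:depool}, it therefore suffices to show that $\varphi(d_c)$ is a multitwist for one non-separating curve $c$. Restricting along an embedding $S_g^1\subset S$, we may assume that the source is $\Gamma_g$. By Theorem \ref{thm:bridson} and Lemma \ref{lem:fill}, we may assume that $S'$ is closed.

Let $\eta$ be a maximal multicurve preserved by the image, possibly empty. Suppose that a component $R$ of $S'\setminus\eta$ is invariant. By maximality, the induced homomorphism $\psi:\Gamma_g\to\mcg(R)$ is irreducible. If $\psi(d_c)$ has finite order, then $\psi$ is trivial by Proposition \ref{prop:torsion}.

Otherwise Theorem \ref{thm:cover} gives a branched cover $\overline R\to\overline S$, of degree $d$ say. As $g'\geq d(g-1)+1$, we have $d<4^g$. No nontrivial deck transformation is isotopic to the identity, so each $f\in\Gamma_g$ has a unique lift in the class $\psi(f)$. These lifts act on the fiber over a point of $\partial S_g^1$. Together with the monodromy of the cover, they define an action of $\widehat\Gamma$ in which $\pi_1(S_g^1)$ is transitive. Proposition \ref{prop:sheets} gives $d=1$. So $R$ has at most one puncture, and $\psi(d_c)$ is a Dehn twist or its inverse.

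In both cases $\psi$ fixes every puncture of $R$. So the components adjacent to $R$ are invariant too. Since $S'$ is connected, either all components are invariant or none is.

Suppose that none is. By Theorem \ref{thm:bgp}, each component $R$ has at least $N_g$ translates. So $|\chi(R)|\leq(2g'-2)/N_g<K-1$, and $R$ has at most $K$ punctures. The dual graph of $\eta$ has at most $2g'-2<B$ vertices. This contradicts Proposition \ref{prop:graph}.

Thus $\varphi(d_c)$ fixes each curve of $\eta$ together with its two sides, and restricts to a multitwist on each component. Hence it is a multitwist.
\end{proof}

\appendix
\section{Sharpness of the bound}\label{app}

The following example is due to Ivanov--McCarthy \cite{IM}; see also \cite[Appendix A]{DP}. Suppose that $S$ is not closed. Then $\pmcg(S)$ surjects onto the mapping class group of $\overline S$ with one marked point. The mod $2$ homology cover of $\overline S$ is characteristic and has genus $(g-1)4^g+1$. Puncture it at one preimage of the marked point to obtain $S'$. Taking the lift that fixes this puncture defines $\varphi:\pmcg(S)\to\pmcg(S')$.

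Each preimage of a non-separating curve $c$ covers it twice. So $\varphi(d_c)^2$ is a nontrivial multitwist with all exponents equal to $1$. Hence $\varphi(d_c)$ is not a multitwist, and $\varphi$ is not induced by a multi-embedding.

\end{document}
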